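\documentclass[11pt]{amsart}

\usepackage{latexsym,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{rema}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}

\def\R{\mathbb R}
\def\tr{\mathrm{tr}}
\def\div{\mathrm{div}}
\def\Ric{\mathrm{Ric}}
\def\<{\langle}
\def\>{\rangle}
\def\p{\partial}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}

\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness of the Horowitz-Myers soliton]{A static uniqueness theorem for the Horowitz-Myers soliton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a conformally compact static vacuum $3$-manifold without horizon, whose conformal infinity is a flat torus, is a Horowitz-Myers soliton. This removes the convexity and mass assumptions from the theorem of Galloway, Surya and Woolgar. The proof combines a flux formula for graphs over a static space, valid in all dimensions, with a lower bound for the curvature of the Fermat metric.
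\end{abstract}

\maketitle

\section{Introduction}

A classical principle in general relativity says that a static vacuum spacetime without black holes is determined by its geometry at infinity. When the cosmological constant is negative, such a spacetime has the form $-V^2dt^2+g$, where $(M^n,g)$ is a Riemannian manifold and the function $V>0$ satisfies
\begin{equation}\label{static}
\nabla^2V=V(\Ric_g+ng),\qquad \Delta V=nV.
\end{equation}
If the conformal infinity is a round sphere, then $(M,g)$ is the hyperbolic space. This goes back to Boucher-Gibbons-Horowitz \cite{BGH} and was proved in increasing generality, by means of positive mass theorems, in \cite{CH,Qing,Wang}.

This paper deals with the case of a flat torus at infinity. We work in the following class.

\begin{defi}\label{def}
Let $n\ge3$. A solution $(M^n,g,V)$ of \eqref{static} with $V>0$ is called a regular static space with flat infinity if
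\begin{enumerate}
\item $M$ is the interior of a compact connected manifold $\overline M$ with boundary $N$;
\item $U:=V^{-1}$ extends to a smooth defining function of $N$, and the Fermat metric $\bar g:=U^2g$ extends to a smooth metric on $\overline M$;
\item $(N,\hat g)$, where $\hat g=\bar g|_N$, is a flat torus.
\end{enumerate}
\end{defi}

The known models were found by Horowitz and Myers \cite{HM}. Choose a simple closed geodesic of $(N,\hat g)$. Let $\ell$ be its length and let $\theta$ be the parallel unit $1$-form dual to its direction. On $(\rho_0,\infty)\times N$ put
\begin{equation}\label{HM}
g=\frac{d\rho^2}{\rho^2\big(1-(\rho_0/\rho)^n\big)}+\rho^2\Big(\hat g-\frac{\rho_0^n}{\rho^n}\,\theta^2\Big),\qquad V=\rho,\qquad \rho_0=\frac{4\pi}{n\ell}.
\end{equation}
The completion is a smooth static space, diffeomorphic to $\R^2\times T^{n-2}$. It is called a {\it Horowitz-Myers soliton}, or AdS soliton. Its mass is negative. Horowitz and Myers conjectured that the soliton of the shortest geodesic has the least mass among all metrics with the same infinity and $R_g\ge-n(n-1)$. Brendle and Hung \cite{BH1,BH2} proved this, together with the rigidity statement, for $n\le7$. However, a static metric is only a critical point of the mass, so their theorem does not exclude static solutions of larger mass. The following problem, which arises from \cite{HM} and was taken up in \cite{GSW1,GSW2,ACD}, has remained open.

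\medskip

\noindent{\bf Conjecture 1.} {\it Every $3$-dimensional regular static space with flat infinity is a Horowitz-Myers soliton.}

\medskip

The closest result is due to Galloway, Surya and Woolgar \cite{GSW1,GSW2}. They used the null splitting theorem to prove uniqueness when the mass is negative and the level sets of $V$ near infinity satisfy a pointwise convexity condition in the Fermat metric. In higher dimensions they also need a condition on the fundamental group. Anderson, Chru\'sciel and Delay \cite{ACD} proposed to extend the isometries of the conformal infinity to the interior. The range of validity of the extension theorem that they use is not known, see the discussion in \cite{HW} and the recent high-dimensional examples of Delay \cite{Delay}. Chru\'sciel, Galloway and Potaux \cite{CGP} adapted the argument of \cite{Wang} to toroidal infinities. For uniqueness in the presence of a horizon we refer to \cite{CS,LN,Bor,HW}.

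In this paper we prove Conjecture 1. Our flux formula resembles one in the work of Ge, Wang, Wu and Xia \cite{GWWX} on graphs over Kottler space, which builds on \cite{Lam,dLG}. They regard a graph as a hypersurface of the Einstein manifold
\[
(\R\times M,\ \tilde g=V^2dt^2+g).
\]
Its first Newton tensor is divergence free and $\p_t$ is a Killing field. Hence the difference between the mass of the graph and the mass of the base is an integral of the second mean curvature $S_2$. This works over a base of nonconstant curvature and negative mass, because only \eqref{static} is used. In our setting the base is the unknown, and the graph serves as a probe. We take multivalued graphs which are tilted at infinity and minimal to first order. For them $S_2$ has a sign, and the flux at infinity measures one component of the asymptotic data of the base.

To state the results, let $z$ be the $\bar g$-distance to $N$. By Lemma \ref{lemm_exp} below there is a symmetric $2$-tensor $\tau$ on $N$ such that
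\begin{equation}\label{tau}
\bar g=dz^2+\hat g+z^n\tau+O(z^{n+1}).
\end{equation}
The mass is a positive multiple of $\int_N\tr_{\hat g}\tau$. For a closed $1$-form $\a$ on $M$ set
\begin{equation}\label{B}
B_\a=V\nabla\a+dV\otimes\a+\a\otimes dV.
\end{equation}
If $\a=dh$ locally, then $sB_\a$ is the second fundamental form of the graph $\{t=sh\}$, to first order in $s$. We identify $H^1(N;\R)$ with the space of parallel $1$-forms on $N$, and we raise indices on $N$ with $\hat g$.

\begin{theo}\label{thm_flux}
Let $(M^n,g,V)$ be a regular static space with flat infinity. Let $c\in H^1(\overline M;\R)$ and let $a$ be its restriction to $N$. Then $c$ is represented on $M$ by a closed form $\a$ with $\tr_gB_\a=0$ and
\begin{equation}\label{eq_flux}
\int_N\tau(a,a)\,d\mu_{\hat g}=\frac2n\int_MV|B_\a|_g^2\,dv_g\ \ge\ 0 .
\end{equation}
If the left hand side vanishes, then $\a$ extends to a $\bar g$-parallel form on $\overline M$ which equals $a$ along $N$ and satisfies $\<dU,\a\>_{\bar g}=0$.
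\end{theo}

The equality case characterizes the solitons in every dimension.

\begin{theo}\label{thm_n}
A regular static space $(M^n,g,V)$ with flat infinity is a Horowitz-Myers soliton if and only if the image of $H^1(\overline M;\R)\to H^1(N;\R)$ contains an $(n-2)$-dimensional subspace on which $\int_N\tau(a,a)\,d\mu_{\hat g}\le0$.
\end{theo}

Convexity of the level sets near infinity, as assumed in \cite{GSW2}, implies $\tau\le0$ at every point of $N$. Theorem \ref{thm_n} asks for this only on average and in $n-2$ directions. In dimension three no assumption is needed, because of the next result.

\begin{theo}\label{thm_sign}
Let $(M^3,g,V)$ be a regular static space with flat infinity. Then its Fermat metric has nonnegative sectional curvature. In particular $\tau\le0$.
\end{theo}

The proof is a minimum principle for the least sectional curvature. It follows the pattern of the pinching estimates for three-dimensional Ricci solitons \cite{Ham,Ivey,Chen}. Related curvature identities for quasi-Einstein metrics can be found in \cite{CSW,HPW}.

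Theorems \ref{thm_flux} and \ref{thm_sign} give opposite signs to the same quantity, and our main result follows.

\begin{theo}\label{thm_main}
Conjecture 1 is true. That is, every regular static space $(M^3,g,V)$ with flat infinity is isometric to a Horowitz-Myers soliton \eqref{HM}, with $V=\rho$.
\end{theo}

Nothing is assumed here about the mass, the topology or the orientability of $M$.

\begin{rema}
Harvie and Wang \cite{HW} showed that a $3$-dimensional static space with flat toroidal infinity and a nonempty nondegenerate horizon is a Kottler space, provided that no horizon component is a sphere. Theorem \ref{thm_main} supplies the remaining case of an empty horizon. For $n\ge4$ we prove only the conditional Theorem \ref{thm_n}, since Section 4 is specific to dimension three.
\end{rema}

\section{The Fermat metric}

Throughout the paper $\nabla$, $\Delta$ and $\div$ refer to $g$, while $\bar\nabla$, $\bar\Delta$ and $\overline{\Ric}$ refer to $\bar g$. Equations \eqref{static} say that $\Ric_{\tilde g}=-n\tilde g$, and they imply $R_g=-n(n-1)$. Since $\tilde g=U^{-2}(dt^2+\bar g)$, the formula for a conformal change gives
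\[
-nU^{-2}(dt^2+\bar g)=\overline{\Ric}+(n-1)\frac{\bar\nabla^2U}{U}+\Big(\frac{\bar\Delta U}{U}-n\frac{|\bar\nabla U|^2}{U^2}\Big)(dt^2+\bar g).
\]
Taking first the $dt^2$ component and then the remaining ones, we get
\begin{align}
U\bar\Delta U&=n\big(|\bar\nabla U|^2-1\big),\label{F1}\\
U\,\overline{\Ric}&=-(n-1)\bar\nabla^2U.\label{F2}
\end{align}

In a collar $[0,z_0)\times N$ we write $\bar g=dz^2+\g_z$. The following expansion is a case of the familiar Fefferman-Graham expansion. All remainders are smooth up to $N$, so they may be differentiated.

\begin{lemm}\label{lemm_exp}
We have $\g_z=\hat g+z^n\tau+O(z^{n+1})$ for some symmetric $2$-tensor $\tau$ on $N$, and $U=z+O(z^{n+1})$.
\end{lemm}

\begin{proof}
By \eqref{F1} and \eqref{F2}, $|\bar\nabla U|=1$ and $\bar\nabla^2U=0$ along $N$. Hence
\[
\g_z=\hat g+z^j\g_{(j)}+O(z^{j+1}),\qquad U=z+z^{j+1}u_{(j)}+O(z^{j+2})
\]
holds for $j=2$. Suppose that it holds for some $j$ with $2\le j<n$. As $\hat g$ is flat, the tangential components satisfy, up to $O(z^{j-1})$,
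\[
\overline{\Ric}=-\tfrac12j(j-1)z^{j-2}\g_{(j)},\qquad U^{-1}\bar\nabla^2U=\tfrac12jz^{j-2}\g_{(j)}.
\]
So \eqref{F2} gives $(j-n)\g_{(j)}=0$, that is, $\g_{(j)}=0$. Then $\overline{\Ric}(\p_z,\p_z)=O(z^{j-1})$, and the normal component of \eqref{F2} gives $u_{(j)}=0$. The lemma follows by induction.
\end{proof}

For the soliton \eqref{HM} we have $U=1/\rho$ and
\begin{equation}\label{HMbar}
\bar g=\frac{dU^2}{\Theta(U)}+\Theta(U)\,\theta^2+(\hat g-\theta^2),\qquad\Theta(U)=1-\rho_0^nU^n.
\end{equation}
Therefore $\tau=-\rho_0^n\theta^2$. The geodesic dual to $\theta$ bounds a disk, and the image of $H^1(\overline M;\R)$ in $H^1(N;\R)$ is the orthogonal complement of $\theta$. This proves the ``only if'' part of Theorem \ref{thm_n}.

\section{The flux of graphs over a static space}

For a closed $1$-form $\a$ on $M$ we define
\[
T_\a=(\tr_gB_\a)g-B_\a,\qquad Y_\a=V^2\a^\sharp ,
\]
where $\sharp$ is taken with respect to $g$. These are the first order terms of the Newton tensor of the graph and of the tangential part of $\p_t$. The next lemma is the polarized second order term of the flux formula used in \cite[Section 3]{GWWX}, see also \cite{ALM}. It is closely related to the Reilly type formula of Li and Xia \cite{LX}.

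\begin{lemm}\label{lemm_div}
For closed $1$-forms $\a,\b$ we have
\begin{equation}\label{eq_div}
\div(T_\a Y_\b)=V\big(\tr_gB_\a\,\tr_gB_\b-\<B_\a,B_\b\>_g\big).
\end{equation}
In particular the left hand side is symmetric in $\a$ and $\b$.
\end{lemm}

\begin{proof}
Write locally $\a=d(f/V)$. By \eqref{B} and \eqref{static},
\begin{equation}\label{Bf}
B_\a=\nabla^2f-f(\Ric_g+ng),\qquad\tr_gB_\a=\Delta f-nf.
\end{equation}
Since $R_g$ is constant, $\div\,\Ric_g=0$, and so
\[
\div B_\a=d\Delta f+\Ric_g(\nabla f,\cdot)-(\Ric_g+ng)(\nabla f,\cdot)=d\,\tr_gB_\a.
\]
Thus $\div\,T_\a=0$. By \eqref{B}, the symmetric part of $\nabla Y_\b$ is $VB_\b$. Now \eqref{eq_div} follows.
\end{proof}

In terms of the Fermat metric, $Y_\a$ is the $\bar g$-dual of $\a$, and
\begin{equation}\label{Bbar}
B_\a=U^{-1}\Big(\bar\nabla\a-\frac{\<dU,\a\>_{\bar g}}{U}\,\bar g\Big).
\end{equation}

\medskip

\noindent{\it Proof of Theorem \ref{thm_flux}.} We divide the proof into three steps.

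\smallskip

\noindent{\bf Step 1:} {\it the choice of $\a$.} We pull $a$ back to the collar. There any closed representative of $c$ differs from $a$ by an exact form. Hence $c$ has a closed representative $\a_0$, smooth on $\overline M$, which equals $a$ near $N$. By Lemma \ref{lemm_exp},
\begin{equation}\label{a0}
|\bar\nabla\a_0|_{\bar g}=O(z^{n-1}),\qquad\tr_{\bar g}\bar\nabla\a_0=O(z^n),\qquad U^{-1}\<dU,\a_0\>_{\bar g}=O(z^n).
\end{equation}
Then \eqref{Bbar} gives
\begin{equation}\label{B0}
|B_{\a_0}|_g=O(z^n),\qquad\tr_gB_{\a_0}=O(z^{n+1}).
\end{equation}

Next we solve
\begin{equation}\label{eqf}
\Delta f-nf=-\tr_gB_{\a_0}.
\end{equation}
Let $M_\delta$ be the complement of the collar $\{z<\delta\}$, and let $f_\delta$ be the solution on $M_\delta$ with zero boundary values. By the maximum principle the $f_\delta$ are uniformly bounded. From $\Delta V=nV$ and $|\nabla V|_g=V|\bar\nabla U|$ we obtain
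\[
(\Delta-n)U^{n-1}=\big(n(n-1)|\bar\nabla U|^2-n^2\big)U^{n-1},
\]
which is at most $-U^{n-1}$ near $N$. In view of \eqref{B0}, a large multiple of $U^{n-1}$ is a barrier for $\pm f_\delta$, uniformly in $\delta$. So a subsequence converges to a solution $f$ of \eqref{eqf} with $f=O(z^{n-1})$. The metric $g$ has bounded geometry, and the gradient of the right hand side of \eqref{eqf} is also $O(z^{n+1})$. Schauder estimates on balls of a fixed $g$-radius therefore give
\[
|f|+|\nabla f|_g+|\nabla^2f|_g=O(z^{n-1}).
\]
Put $\b=d(f/V)$ and $\a=\a_0+\b$. Then $\tr_gB_\a=0$ by \eqref{Bf}. Since $Y_\b=V\nabla f-f\nabla V$, we have
\begin{equation}\label{beta}
|B_\b|_g=O(z^{n-1}),\qquad|Y_\b|_g=O(z^{n-2}).
\end{equation}

\smallskip

\noindent{\bf Step 2:} {\it the flux at infinity.} Let $N_\delta=\p M_\delta$, with outer $g$-unit normal $\nu=-U\p_z$. We use the symmetry in Lemma \ref{lemm_div} to write the mixed term with $T_{\a_0}$, and obtain
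\begin{equation}\label{three}
-\int_{M_\delta}V|B_\a|_g^2\,dv_g=\int_{N_\delta}\Big(T_{\a_0}(Y_{\a_0},\nu)+2T_{\a_0}(Y_\b,\nu)+T_\b(Y_\b,\nu)\Big)d\mu_g .
\end{equation}
The area element is $d\mu_g=\delta^{1-n}(1+o(1))\,d\mu_{\hat g}$. By \eqref{B0} and \eqref{beta}, the second and third terms contribute $O(\delta^{n-1})$ and $O(\delta^{n-2})$. Both tend to zero, because $n\ge3$.

For the first term, note that $Y_{\a_0}$ is tangent to $N_\delta$ and that $\bar\nabla\a_0$ is symmetric. By \eqref{Bbar} and Lemma \ref{lemm_exp},
\[
T_{\a_0}(Y_{\a_0},\nu)=\bar\nabla\a_0(\p_z,Y_{\a_0})=\tfrac12\p_z|a|^2_{\g_z}=-\tfrac n2\,\delta^{n-1}\tau(a,a)+O(\delta^n).
\]
Letting $\delta\to0$ in \eqref{three} yields \eqref{eq_flux}.

\smallskip

\noindent{\bf Step 3:} {\it the case of equality.} In this case $B_\a=0$, so $Y=Y_\a$ is a Killing field of $g$. It commutes with $\Delta$, and hence $\Delta(YV)=n\,YV$. Consequently the function
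\[
\psi=\frac{YV}{V}=-\frac{\<dU,\a\>_{\bar g}}{U}
\]
satisfies $\div(V^2\nabla\psi)=0$. By \eqref{a0} and \eqref{beta}, $\psi=O(z^{n-2})$. The maximum principle gives $\psi=0$, and then \eqref{Bbar} shows that $\bar\nabla\a=0$. Parallel transport along the $z$-lines extends $\a$ smoothly to $\overline M$. Finally $|\b|_{\bar g}=U|Y_\b|_g\to0$, so $\a=a$ along $N$. \qed

\section{The curvature of the Fermat metric}

In this section $n=3$. {\it All norms, derivatives and curvatures in this section refer to $\bar g$, and we omit the bars on them.} We compute in orthonormal frames and sum over repeated indices, unless we say otherwise. Our convention is
\[
\nabla_i\nabla_j\omega_k-\nabla_j\nabla_i\omega_k=R_{ijkl}\omega_l,
\]
so that $R_{1212}$ is a sectional curvature. Set
\[
\xi=\frac{\nabla U}{U},\qquad K=\frac R2\,\bar g-\Ric .
\]
The tensor $K$ is divergence free. For a unit vector $e$, the number $K(e,e)$ is the sectional curvature of the plane $e^\perp$. Let $k_1\le k_2\le k_3$ be the eigenvalues of $K$, with an orthonormal eigenbasis $e_1,e_2,e_3$ at a given point. If $\{i,j,l\}=\{1,2,3\}$, then (without summation)
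\begin{equation}\label{eigen}
R_{ijij}=k_l,\qquad R_{ii}=k_j+k_l,\qquad R=2(k_1+k_2+k_3).
\end{equation}
The components of the curvature tensor with three distinct indices vanish in this basis. Equation \eqref{F2} reads $\nabla^2U=-\frac12U\,\Ric$, or equivalently
\begin{equation}\label{dxi}
\nabla_i\xi_j=-\tfrac12R_{ij}-\xi_i\xi_j.
\end{equation}

\begin{lemm}\label{lemm_cod}
We have
\begin{equation}\label{codazzi}
\nabla_iK_{jk}-\nabla_jK_{ik}=\xi_iK_{jk}-\xi_jK_{ik}+\delta_{ik}K_{jl}\xi_l-\delta_{jk}K_{il}\xi_l .
\end{equation}
In particular, in the eigenbasis and for each $j$,
\begin{equation}\label{cod1}
\nabla_1K_{1j}=\nabla_jK_{11}+(k_j-k_1)\xi_j .
\end{equation}
\end{lemm}

\begin{proof}
The Ricci identity for $dU$, applied to $\nabla^2U=-\frac12U\,\Ric$, gives
\begin{equation}\label{ric}
\nabla_iR_{jk}-\nabla_jR_{ik}=\xi_jR_{ik}-\xi_iR_{jk}-2R_{ijkl}\xi_l.
\end{equation}
We contract $i$ with $k$ and use the Bianchi identity to get
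\begin{equation}\label{dR}
\tfrac12\nabla_jR=3R_{jl}\xi_l-R\,\xi_j.
\end{equation}

It suffices to check \eqref{codazzi} in the eigenbasis. Both sides are antisymmetric in $i,j$. If $i,j,k$ are distinct, both sides vanish by \eqref{ric}. It remains to consider $k=i\ne j$. Let $l$ be the third index, and do not sum. By \eqref{eigen}, \eqref{ric} and \eqref{dR},
\[
\nabla_iR_{ji}-\nabla_jR_{ii}=(k_j-k_l)\xi_j,\qquad\tfrac12\nabla_jR=(k_i+k_l-2k_j)\xi_j .
\]
Therefore
\[
\nabla_iK_{ji}-\nabla_jK_{ii}=-\tfrac12\nabla_jR-(\nabla_iR_{ji}-\nabla_jR_{ii})=(k_j-k_i)\xi_j,
\]
and this is the right hand side of \eqref{codazzi}.
\end{proof}

At the given point we write
\[
\xi^\perp=\xi_2e_2+\xi_3e_3,\qquad S=(k_2-k_1)\xi_2^2+(k_3-k_1)\xi_3^2 .
\]

\begin{lemm}\label{lemm_lap}
In the eigenbasis,
\begin{equation}\label{lap}
(\Delta K)_{11}=2(\nabla_\xi K)_{11}+2S-(k_2-k_1)(k_3-k_1).
\end{equation}
\end{lemm}

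\begin{proof}
We apply $\nabla_i$ to \eqref{codazzi}, sum over $i$, and set $j=k=1$. Since $K$ is divergence free, the Ricci identity and \eqref{eigen} give
\[
\nabla_i\nabla_1K_{i1}=R_{i1il}K_{l1}+R_{i11l}K_{il}=k_1(k_2+k_3)-2k_2k_3 .
\]
The four terms on the right of \eqref{codazzi} produce, in this order,
\[
k_1\nabla_i\xi_i+(\nabla_\xi K)_{11},\qquad-k_1\nabla_1\xi_1,\qquad\xi_l\nabla_1K_{1l}+k_1\nabla_1\xi_1,\qquad-\sum_ik_i\nabla_i\xi_i .
\]
By \eqref{cod1}, $\xi_l\nabla_1K_{1l}=(\nabla_\xi K)_{11}+S$. By \eqref{dxi} and \eqref{eigen},
\begin{align*}
-\sum_i(k_i-k_1)\nabla_i\xi_i&=S+\tfrac12(k_2-k_1)(k_1+k_3)+\tfrac12(k_3-k_1)(k_1+k_2)\\
&=S+k_2k_3-k_1^2 .
\end{align*}
Adding these up, we find
\[
(\Delta K)_{11}=2(\nabla_\xi K)_{11}+2S-k_1^2+k_1(k_2+k_3)-k_2k_3,
\]
which is \eqref{lap}.
\end{proof}

The term $2S$ in \eqref{lap} has the wrong sign for a minimum principle. It is cancelled exactly if the test vector is rotated in a suitable way.

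\begin{lemm}\label{lemm_test}
Near each point $x\in M$ there is a smooth function $\phi\ge k_1$ such that, at $x$,
\[
\phi=k_1\qquad\hbox{and}\qquad\Delta\phi\le2|\xi|\,|\nabla\phi| .
\]
\end{lemm}

\begin{proof}
Since $\xi^\perp$ is orthogonal to $e_1$, there is a unit vector field $v$ near $x$ such that, at $x$,
\[
v=e_1,\qquad\nabla_1v=-\xi^\perp,\qquad\nabla_2v=\nabla_3v=0.
\]
Let $\phi=K(v,v)$. Then $\phi\ge k_1$, with equality at $x$. At $x$ we have $\nabla_j\phi=\nabla_jK_{11}$ and $K(\Delta v,v)=k_1\<\Delta v,v\>=-k_1|\xi^\perp|^2$. Hence, by \eqref{cod1},
\begin{align*}
\Delta\phi&=(\Delta K)_{11}-4(\nabla_1K)(e_1,\xi^\perp)+2K(\xi^\perp,\xi^\perp)-2k_1|\xi^\perp|^2\\
&=(\Delta K)_{11}-4\<\xi^\perp,\nabla\phi\>-4S+2S .
\end{align*}
Inserting \eqref{lap}, we arrive at
\[
\Delta\phi=2\<\xi-2\xi^\perp,\nabla\phi\>-(k_2-k_1)(k_3-k_1).
\]
The claim follows, because $|\xi-2\xi^\perp|=|\xi|$ and $k_1$ is the least eigenvalue.
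\end{proof}

\noindent{\it Proof of Theorem \ref{thm_sign}.}
Let $w=U^{-4}$. By \eqref{F1},
\begin{equation}\label{w}
\Delta w=8U^{-4}|\xi|^2+12U^{-6}>8U^{-4}|\xi|^2=2|\xi|\,|\nabla w| .
\end{equation}
Fix small $\delta,\varepsilon>0$. Suppose that the continuous function $k_1-\varepsilon w$ attains its minimum over $M_\delta$ at an interior point $x$. Take $\phi$ from Lemma \ref{lemm_test}. Then $\phi-\varepsilon w$ has a local minimum at $x$. So at this point $\nabla\phi=\varepsilon\nabla w$ and, by \eqref{w},
\[
\Delta\phi\ge\varepsilon\Delta w>2|\xi|\,|\nabla\phi|.
\]
This contradicts Lemma \ref{lemm_test}. Thus the minimum is attained on $N_\delta$. Letting $\varepsilon\to0$, we obtain
\[
\min_{M_\delta}k_1=\min_{N_\delta}k_1.
\]
By Lemma \ref{lemm_exp}, the curvature of $\bar g$ is $O(z)$. Letting $\delta\to0$ gives $k_1\ge0$ on $M$.

Finally, let $X$ be a $\hat g$-unit vector tangent to $N$. By Lemma \ref{lemm_exp}, the sectional curvature of the plane spanned by $\p_z$ and $X$ is
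\[
-\tfrac12\p_z^2\g_z(X,X)+O(z^2)=-3z\,\tau(X,X)+O(z^2).
\]
It is nonnegative, and therefore $\tau(X,X)\le0$. \qed

\section{Uniqueness theorems}

We return to general $n$ and to the notation of Section 2. The last ingredient is an integration of the static equations on a local product. A similar step appears in \cite{GSW2}.

\begin{prop}\label{prop_split}
Let $(M^n,g,V)$ be a regular static space with flat infinity. Suppose that $\overline M$ carries $\bar g$-orthonormal parallel $1$-forms $\a_1,\dots,\a_{n-2}$ with $\<dU,\a_i\>_{\bar g}=0$. Then $(M,g,V)$ is a Horowitz-Myers soliton.
\end{prop}

\begin{proof}
Put $\sigma=\bar g-\sum_i\a_i^2$. Locally $\bar g$ is the product of a surface with metric $\sigma$ and a flat $\R^{n-2}$, and $U$ is a function on the surface. Hence $\overline{\Ric}$ is a multiple of $\sigma$. By \eqref{F2} and \eqref{F1} there is a function $\lambda$ with
\[
\bar\nabla^2U=\lambda\sigma,\qquad2U\lambda=n\big(|\bar\nabla U|^2-1\big).
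\]
It follows that
\[
d|\bar\nabla U|^2=2\lambda\,dU=n\big(|\bar\nabla U|^2-1\big)\frac{dU}{U},
\]
so $U^{-n}(1-|\bar\nabla U|^2)$ is constant on $M$. Evaluating at a maximum point of $U$, we see that the constant is $\rho_0^n$, where $\rho_0=\min V>0$. Thus
\[
|\bar\nabla U|^2=\Theta(U):=1-\rho_0^nU^n,\qquad\lambda=\tfrac12\Theta'(U).
\]
In particular the critical set of $U$ is $C=\{V=\rho_0\}$.

The flow of $X=\bar\nabla U/\Theta$ identifies $\overline M\setminus C$ with $[0,\rho_0^{-1})\times N$, the first coordinate being $U$. The forms $\a_i$ are closed and annihilate $X$, so the flow preserves them. Their restrictions $a_i$ to the totally geodesic boundary $N$ are parallel and orthonormal. Hence $\hat g-\sum_ia_i^2=\theta^2$ for a parallel unit form $\theta$ on $N$. On vectors tangent to the level sets of $U$ we have
\[
\mathcal L_X\sigma=\mathcal L_X\bar g=\frac{2\lambda}{\Theta}\,\sigma=\frac{\Theta'}{\Theta}\,\sigma.
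\]
So $\sigma$ restricts to $\Theta\,\theta^2$ on each level set. Therefore $\bar g$ has the form \eqref{HMbar} on $\overline M\setminus C$.

It remains to identify $\rho_0$. At a point of $C$ we have $\lambda=-n\rho_0/2\neq0$, so $U$ has a nondegenerate maximum on the surface factor. Thus $C$ is a submanifold of codimension two. The nearby level curves of $U$ in the surface factor are embedded circles, and they are integral curves of the field dual to $\theta$. Consequently $\theta$ is dual to a simple closed geodesic of $N$, of some length $\ell$.

Let $s$ be the $\bar g$-distance from one of these circles to $C$. By \eqref{HMbar} the circle has length $\ell\sqrt\Theta$. As $s\to0$,
\[
\ell\sqrt{\Theta}=2\pi s\,(1+o(1)),\qquad\sqrt\Theta=|\bar\nabla U|=\frac{n\rho_0}{2}\,s\,(1+o(1)).
\]
Hence $\rho_0=4\pi/(n\ell)$. With $\rho=1/U$, the metric $g$ on $M\setminus C$ is exactly \eqref{HM}. Since $C$ has codimension two, $(M,g)$ is the completion of $M\setminus C$.
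\end{proof}

\noindent{\it Proof of Theorem \ref{thm_n}.}
The ``only if'' part was proved in Section 2. For the converse, choose a $\hat g$-orthonormal basis $a_1,\dots,a_{n-2}$ of the given subspace. By \eqref{eq_flux} and the assumption, $\int_N\tau(a_i,a_i)\,d\mu_{\hat g}=0$ for each $i$. Theorem \ref{thm_flux} then provides $\bar g$-parallel forms $\a_i$ with $\<dU,\a_i\>_{\bar g}=0$ and $\a_i=a_i$ along $N$. They are orthonormal along $N$, and hence everywhere. Now Proposition \ref{prop_split} applies. \qed

\medskip

\noindent{\it Proof of Theorem \ref{thm_main}.}
As $\overline M$ is a compact $3$-manifold bounded by a torus, we have $\chi(\overline M)=\frac12\chi(N)=0$. Its real Betti numbers satisfy $b_0=1$ and $b_3=0$, so $b_1=1+b_2\ge1$. Choose a nonzero class $c\in H^1(\overline M;\R)$. Let $a$ be its restriction to $N$ and let $\a$ be the representative from Theorem \ref{thm_flux}. Theorems \ref{thm_flux} and \ref{thm_sign} give
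\[
0\le\frac23\int_MV|B_\a|_g^2\,dv_g=\int_N\tau(a,a)\,d\mu_{\hat g}\le0 .
\]
Hence we are in the equality case of Theorem \ref{thm_flux}. So $\a$ is $\bar g$-parallel and $\<dU,\a\>_{\bar g}=0$. Since $c\ne0$, the form $\a$ is nonzero, and we may rescale it to have unit length. Proposition \ref{prop_split} with $n=3$ shows that $(M,g,V)$ is a Horowitz-Myers soliton. \qed

\end{document}
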